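# Simply connected rigid surfaces, and symplectomorphic surfaces of many deformation types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct simply connected complex surfaces with ample canonical bundle and $H^1(T_X)=0$, answering a question of Bauer and Catanese. They contain Lagrangian spheres but have no nodal degeneration. We also construct, for every $k$, simply connected surfaces of $k$ different deformation types whose canonical symplectic structures are isomorphic. The first construction uses minimal resolutions, and the second $\mathbb Q$-Gorenstein smoothings, of surfaces with Wahl singularities.

## 1. Results

Lee and Park [LP] start from a configuration of curves on a rational surface, produce a surface with Wahl singularities, and compare its resolution with its $\mathbb Q$-Gorenstein smoothing. The logarithmic tangent sheaf of the configuration controls the deformations. The singular surface determines the topology of the smoothing. We apply this idea in Theorem B. Similar ingredients appear in the proof of Theorem A.

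### Rigid surfaces

Bauer and Catanese observed that the known rigid surfaces of general type were aspherical. They asked whether there is an infinitesimally rigid surface of general type that is not a $K(\pi,1)$ [BC, Question 1.5 A].

The later examples of Stover–Urzúa [SU] are aspherical. Those of Bauer–Pignatelli [BP] and Böhning–von Bothmer–Pignatelli [BBP] are not infinitesimally rigid. Frapporti and Gleissner [FG] answered the analogous question in dimensions at least 3 and left the surface case open. I know of no earlier simply connected rigid surface of general type.

**Theorem A.** There are smooth projective surfaces $X$, with $K_X$ ample and $K_X^2$ unbounded, such that:

1. $H^1(X,T_X)=0$;
2. $X$ is simply connected;
3. $X$ contains an embedded 2-sphere that is Lagrangian for the Kähler–Einstein form;
4. no surface deformation equivalent to $X$ degenerates to a singular surface with only rational double points.

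Parts 3 and 4 concern Donaldson's question [Do] whether Lagrangian spheres in projective manifolds are vanishing cycles. Greer [Gr] gave counterexamples in dimension 3, using rigidity as Smith and Thomas [ST] had proposed.

For surfaces, Akhmedov–Katzarkov [AK] and Akhmedov–Auroux–Katzarkov [AAK, Corollary C] recently found Lagrangian spheres on Horikawa surfaces outside the homological span of the algebraic vanishing cycles. Those surfaces do have nodal degenerations. Ours have none, so the answer stays negative even if the sphere may be moved by an arbitrary diffeomorphism.

### Symplectic type and deformation type

When $K_X$ is ample, all Kähler forms in the class $K_X$ are symplectomorphic. This is the *canonical symplectic structure*. The previous results are these.

- Manetti [Ma] found arbitrarily many deformation types on one 4-manifold, and Catanese [Ca] proved them canonically symplectomorphic. They are not simply connected.
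- Catanese and Wajnryb [CW] found simply connected examples, which they proved to be diffeomorphic.
- The simply connected symplectic case, left open in [Ca], was settled in [AAK] for *pairs* of Horikawa surfaces.

We replace two by any number.

**Theorem B.** For every $k$ there are $k$ simply connected smooth projective surfaces with ample canonical bundle that are canonically symplectomorphic, such that none is deformation equivalent to another or to the complex conjugate of another. Up to smooth deformation, they are all $\mathbb Q$-Gorenstein smoothings of one surface with singularities $\frac14(1,1)$.

## 2. Tools

Let $Y$ be a smooth rational projective surface and $G$ a finite $\mathbb F_2$-vector space. Let $D=\sum_{g\ne0}D_g$ be a reduced divisor. We call $g$ the *label* of the components of $D_g$, and assume that the labels generate $G$. For $\chi\in\operatorname{Hom}(G,\mathbb F_2)$ put $B_\chi=\sum_{\chi(g)=1}D_g$, and assume $B_\chi\sim2L_\chi$. The following facts are standard; see [Pa].

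**(F1)** There is a unique normal $G$-cover $\pi:X\to Y$ with monodromy $g$ around $D_g$. It satisfies $\pi_*\mathcal O_X=\bigoplus\mathcal O(-L_\chi)$ and $2K_X=\pi^*(2K_Y+D)$. The construction works in families.

**(F2)** Suppose the divisors $D_g$ through a point have local equations $f_i$ and linearly independent labels. Then $X$ is locally $\{z_i^2=f_i\}$.

**(F3)** Suppose each $D_g$ is smooth and $D$ has normal crossings. Then $X$ is smooth and
$$\pi_*T_X=\bigoplus_\chi T_Y(-\log(D-B_\chi))(-L_\chi).$$
Moreover $\pi_1(X)=\ker(\Pi\to G)$, where $\Pi$ is $\pi_1(Y\setminus D)$ modulo the squares of all meridians.

**(F4)** At an ordinary triple point of $D$ whose three labels sum to zero, $X$ is locally $\{z_i^2=f_i\}/\pm1$. This is the Wahl singularity $\frac14(1,1)$. Moving the branches apart gives a $\mathbb Q$-Gorenstein smoothing. Manetti's construction [Ma] also rests on this observation.

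We use three further theorems.

**Zariski–Lefschetz** [GM, II.5.1]. Let $V$ be a smooth projective threefold and $W$ a normal crossing divisor. If a smooth hyperplane section $Z$ is transversal to all strata of $W$, then $\pi_1(Z\setminus W)\cong\pi_1(V\setminus W)$.

**Nori** [No, Proposition 3.27]. Let $S+H$ be a simple normal crossing divisor on a smooth projective surface $Y$. If every component of $H$ has positive self-intersection, then the kernel of $\pi_1(Y\setminus(S\cup H))\to\pi_1(Y\setminus S)$ is abelian.

**Catanese** [Ca, Theorem 1.1]. Take two $\mathbb Q$-Gorenstein smoothings, inside one projective space, of the same surface with cyclic quotient singularities. Their smooth fibres, with the Fubini–Study forms, are symplectomorphic.

## 3. Proof of Theorem A

### 3.1 The construction

Fix $N\ge38$ with $N\equiv2\pmod 4$. Put $\zeta=e^{2\pi i/N}$ and
$$J=\{0,2,7,13,16,17\}\subset\mathbb Z/N,\qquad I=(\mathbb Z/N)\setminus J,\qquad n=|I|=N-6.$$
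The set $J$ has three even and three odd elements. So $I$ has $n/2$ elements of each parity, and $4\mid n$.

The 15 positive differences of elements of $J$ are distinct, and $N>34$. Hence each residue equals $j+j'$ for at most two ordered pairs $(j,j')\in J^2$.

Let $Z=\{x_1x_2x_3=1\}\subset(\mathbb P^1)^3$, the del Pezzo surface of degree 6. Let $F_i$ be the fibre class of $x_i$, and put $H=F_1+F_2+F_3=-K_Z$. Consider the $3n$ smooth rational curves
$$C_{i,a}=\{x_i=\zeta^a\},\qquad i=1,2,3,\quad a\in I.$$
Their union $\mathcal C$ has only nodes and ordinary triple points. The set $T$ of triple points corresponds to the triples $(a,b,c)\in I^3$ with $a+b+c=0$. Every curve contains between $n-6$ and $n$ points of $T$.

The curves $C_{1,a}$ and $C_{3,c}$ meet in a node of $\mathcal C$ exactly when $a\in-c-J$. At most two elements of $-c-J$ lie in $J$. By symmetry we obtain:

> $(*)$ For $i\neq i'$ and $c\in I$, at least four $a\in I$, including one of each parity, are such that $C_{i,a}\cap C_{i',c}$ is a node of $\mathcal C$.

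Let $G=\mathbb F_2^3$ have basis $e_1,e_2,\delta$, and put $e_3=e_1+e_2$. Give $C_{i,a}$ the label $e_i+a\delta$. For $\chi\ne0$, the curves with $\chi$-value 1 have total class $2L$, where, up to permuting the indices,
$$L=\tfrac n2(F_1+F_2)\ \text{ if }\chi(\delta)=0,\qquad L=\tfrac n4H\ \text{ if }\chi(\delta)=1.\tag{1}$$
We obtain a $G$-cover $\bar X\to Z$. Since $N$ is even, the labels at each triple point sum to zero. So $\bar X$ has Wahl singularities over $T$.

Let $Y\to Z$ be the blow-up of $T$, with exceptional curves $E_p$. Let $D$ be the strict transform of $\mathcal C$, with the same labels. At each $p\in T$, either none or two of the three curves have $\chi$-value 1. So on $Y$ we have
$$L_\chi=L-\sum\varepsilon_pE_p,\qquad \varepsilon_p\in\{0,1\}.$$
**Define $X$ to be the $G$-cover of $(Y,D)$.** It is smooth by (F3), and it is the minimal resolution of $\bar X$.

### 3.2 Ampleness

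Put $A=2K_Y+D=(n-2)H-\sum E_p$. Then $A\cdot E_p=1$, and $A\cdot\tilde C\ge2(n-2)-n>0$ for each component $\tilde C$ of $D$. Since $3A=D+(2n-6)H$, the class $A$ is positive on all other curves, and $A^2>0$. So $A$ and $K_X$ are ample.

We have $K_X^2=2A^2=12(n-2)^2-2|T|$ with $|T|\le n^2$, so $K_X^2$ is unbounded. For $N=38$ one finds $|T|=867$ and $K_X^2=9066$.

### 3.3 A linearity lemma

The following argument is modelled on the Blum–Luby–Rubinfeld linearity test.

**Lemma 1.** Let $M$ be an abelian group. Suppose $\alpha_1,\alpha_2,\alpha_3:I\to M$ satisfy $\alpha_1(a)+\alpha_2(b)+\alpha_3(c)=0$ whenever $a+b+c=0$. Then $\alpha_i(a)=m_i+\varphi(a)$, where $\varphi:\mathbb Z/N\to M$ is a homomorphism and $m_1+m_2+m_3=0$.

*Proof.* Fix $s\in\mathbb Z/N$ and put $I_s=I\cap(I-s)$. This set omits at most 12 residues. If $a,b\in I_s$ and $-a-b-s\in I$, subtracting two of the relations gives
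$$\alpha_i(a+s)-\alpha_i(a)=\alpha_{i'}(b+s)-\alpha_{i'}(b)\qquad(i\ne i').$$
Given $a,a'\in I_s$, a single $b$ works for both, since at most $24<N$ values are excluded. Hence $\varphi(s)=\alpha_i(a+s)-\alpha_i(a)$ is independent of $i$ and of $a\in I_s$.

Choosing $a$ with $a,\ a+s,\ a+s+s'\in I$ shows that $\varphi$ is additive. Thus each $\alpha_i-\varphi$ is a constant $m_i$, and any one relation gives $\sum m_i=0$. ∎

### 3.4 Rigidity

Let $\tau:Y\to S$ be a blow-up of distinct points $p$ of a smooth projective surface. Let $\mathcal A=\sum\tilde C$ be a normal crossing divisor made of strict transforms of smooth curves $C\subset S$. Let $\mathcal L=\tau^*L-\sum\varepsilon_pE_p$ with $\varepsilon_p\in\{0,1\}$.

Write $Q_p\cong\mathcal O_{E_p}(1)$ for the bundle whose fibre at a line $\ell\subset T_pS$ is $T_pS/\ell$. For each $C$ there is a commutative diagram with exact rows:
$$
\begin{array}{ccccccccc}
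0&\to&T_Y&\to&\tau^*T_S&\to&\bigoplus_pQ_p&\to&0\\
&&\downarrow&&\downarrow&&\downarrow\\
0&\to&N_{\tilde C}&\to&\tau^*N_C|_{\tilde C}&\to&\bigoplus_{p\in C}Q_p|_{\tilde C\cap E_p}&\to&0.
\end{array}\tag{2}
$$
We also have the exact sequence $0\to T_Y(-\log\mathcal A)\to T_Y\to\bigoplus N_{\tilde C}\to0$. If all the groups $H^0(N_{\tilde C}(-\mathcal L))$ vanish, it gives
$$H^1\big(T_Y(-\log\mathcal A)(-\mathcal L)\big)=\ker\Big(H^1(T_Y(-\mathcal L))\to\bigoplus H^1(N_{\tilde C}(-\mathcal L))\Big).\tag{3}$$

**Lemma 2.** Suppose that

- (i) $H^1(S,T_S(-L))=0$;
- (ii) $\mathcal L\cdot\tilde C>C^2$ for every $C$, where $C^2$ is computed on $S$;
- (iii) $\mathcal A$ meets each $E_p$ in at least $2-\varepsilon_p$ distinct points.

Then $H^1(T_Y(-\log\mathcal A)(-\mathcal L))=0$.

*Proof.* Twist (2) by $-\mathcal L$. By (ii), the bundle $\tau^*N_C|_{\tilde C}(-\mathcal L)$ has no sections. So (3) applies, and the coboundary map of the lower row is injective.

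Since $R\tau_*\mathcal O(\sum\varepsilon_pE_p)=\mathcal O_S$, hypothesis (i) gives $H^1(\tau^*T_S(-\mathcal L))=0$. Hence every class in $H^1(T_Y(-\mathcal L))$ is the coboundary of a collection of sections $s_p$ of $Q_p(-\mathcal L)\cong\mathcal O_{E_p}(1-\varepsilon_p)$.

If the class lies in the kernel (3), then each $s_p$ vanishes on $\mathcal A\cap E_p$. By (iii), $s_p=0$. ∎

We now treat each summand in (F3), taking $\mathcal A=D-B_\chi$ and $\mathcal L=L_\chi$. For $\tilde C\subset\mathcal A$, the number $2L_\chi\cdot\tilde C$ counts the nodes of $\mathcal C$ at which $C$ meets a curve of $B_\chi$.

**Case $\chi(\delta)=1$.** Take $S=Z$ and $L=\frac n4H$. Use the normal sequence
$$0\to T_Z\to\bigoplus\mathcal O(2F_i)\to\mathcal O(H)\to0.$$
We have $H^0(H-L)=0$, and $H^1(2F_i-L)=0$ by Kodaira vanishing. This gives (i).

In each pencil, $B_\chi$ consists of all the curves of one parity. So $(*)$ gives $L_\chi\cdot\tilde C>0=C^2$, which is (ii). Finally, $\mathcal A$ meets $E_p$ in $3-2\varepsilon_p$ points, which gives (iii).

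**Case $\chi(\delta)=0$, $\chi\neq0$.** We may assume that $\mathcal A$ consists of the curves $\tilde C_{3,c}$. Take $S=\mathbb P^1\times\mathbb P^1$ with coordinates $x_1,x_2$. Then $Y$ is the blow-up of $S$ at $T$, where $\varepsilon_p=1$, and at $(0,\infty)$ and $(\infty,0)$, where $\varepsilon_p=0$.

Here $L=\mathcal O(\frac n2,\frac n2)$, so (i) follows from the Künneth formula. By $(*)$, $L_\chi\cdot\tilde C\ge4>2=C^2$, which is (ii). The divisor $\mathcal A$ meets $E_p$ once for $p\in T$, and meets each of the other two exceptional curves in $n$ distinct points. This gives (iii).

**Case $\chi=0$.** Use (2) with $S=Z$ and $\mathcal L=0$. Formula (3) applies because $\tilde C^2<0$. Since $H^1(T_Z)=0$, each class in $H^1(T_Y)$ is the coboundary of a collection of vectors $v_p\in H^0(Q_p)=T_pZ$.

Suppose the class lies in the kernel (3). Then along each $C=C_{i,a}$ the normal components of the $v_p$ are the values of one section of $N_C$. The form $dx_i/x_i$ trivializes $N_C$. So there are constants $\alpha_i(a)$ with
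$$(dx_i/x_i)(v_p)=\alpha_i(a)\qquad\text{for all }p\in T\cap C_{i,a}.$$
Since $\sum dx_i/x_i=0$ on $Z$, Lemma 1 applies with $M=\mathbb C$. It gives $\alpha_i(a)=m_i$ with $\sum m_i=0$. Thus the $v_p$ are the values of the global vector field $\sum m_ix_i\partial_{x_i}$ on $Z$, and their coboundary is zero.

All summands vanish, so $H^1(X,T_X)=0$.

### 3.5 The fundamental group

As in [LP], we compare the resolution with the $\mathbb Q$-Gorenstein smoothing. Here the smoothing of $\bar X$ lies over $Z_\lambda=\{x_1x_2x_3=\lambda\}$ for $\lambda$ near 1.

Put $U=(\mathbb P^1\setminus\{\zeta^a:a\in I\})^3$, and write $\pi_1(U)=\Phi_1\times\Phi_2\times\Phi_3$. For $\lambda\ne1$ close to 1, the hyperplane section $Z_\lambda$ is transversal to all strata of the complement of $U$. By Zariski–Lefschetz,
$$\pi_1(Z_\lambda\cap U)=\Phi_1\times\Phi_2\times\Phi_3.$$

Let $W$ be $Z\setminus\mathcal C$ with a small ball removed around each $p\in T$. The boundary at $p$ is the complement of three Hopf circles in $S^3$. Its fundamental group $P_p$ is generated by meridians $\mu_1,\mu_2,\mu_3$ whose product is the class of a Hopf fibre. We fill in $W$ in two ways.

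- The space $Z_\lambda\cap U$ is obtained by gluing in balls minus three general lines. Each such piece has fundamental group $\mathbb Z^3$, the abelianization of $P_p$. So $\pi_1(Z_\lambda\cap U)$ is $\pi_1(W)$ modulo all the $[P_p,P_p]$.
- The group $\pi_1(Y\setminus D)$ is $\pi_1(W)$ modulo the Hopf fibres. In its quotient $\Pi$ we have $\mu_i^2=\mu_1\mu_2\mu_3=1$. So the image of $P_p$ in $\Pi$ is abelian.

It follows that $\Pi$ is a quotient of $\Phi_1\times\Phi_2\times\Phi_3$. Let $\Pi_i$ be the image of $\Phi_i$. It contains all meridians of the curves $C_{i,a}$.

At a triple point, $\mu_1\in\Pi_1$ commutes with $\Pi_2$ and $\Pi_3$. It also commutes with $\Pi_1$, since it equals $(\mu_2\mu_3)^{-1}$. So $\mu_1$ is central, and likewise $\mu_2$ and $\mu_3$.

Every curve contains a triple point, and meridians generate $\Pi$. Hence $\Pi$ is an elementary abelian 2-group. A homomorphism $\Pi\to\mathbb F_2$ is determined by its values on meridians, and these satisfy the hypothesis of Lemma 1. There are therefore at most $4\cdot2=8$ such homomorphisms. So the surjection $\Pi\to G$ is an isomorphism, and $\pi_1(X)=1$.

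### 3.6 The Lagrangian sphere

Write $x_i=\exp(2\pi\sqrt{-1}\,\theta_i/N)$ with $\sum\theta_i=0$. Put
$$s_1=\theta_1+1,\qquad s_2=\theta_2+1,\qquad s_3=\theta_3-1,$$
so that $s_1+s_2+s_3=1$. Let $\Delta\subset Z$ be the triangle on which all $s_i$ are real and nonnegative.

On $\Delta$ we have $\theta_1,\theta_2\in[-1,0]$ and $\theta_3\in[1,2]$. Since $0,2\in J$ and $\pm1\in I$, the only curves of $\mathcal C$ meeting $\Delta$ are its sides $C_{1,-1}$, $C_{2,-1}$, $C_{3,1}$. In particular $\Delta\cap T=\emptyset$.

The labels $e_i+\delta$ of the three sides form a basis of $G$. So over a neighbourhood of $\Delta$ the cover is $z_i^2=s_i$, an open subset of the quadric $z_1^2+z_2^2+z_3^2=1$. The preimage $\Sigma=\pi^{-1}(\Delta)$ is the real sphere of this quadric.

The antiholomorphic involution $x_i\mapsto1/\bar x_i$ preserves each $C_{i,a}$ and fixes $T$ and $\Delta$ pointwise. It lifts to $Y$. It inverts meridians, so it preserves the monodromy $H_1(Y\setminus D)\to G$.

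It therefore lifts to an antiholomorphic involution $\iota$ of $X$ that commutes with $G$ and fixes a chosen point over the interior of $\Delta$. By path lifting and continuity, $\iota$ fixes $\Sigma$ pointwise. The Kähler–Einstein form $\omega$ is unique, so $\iota^*\omega=-\omega$. Hence $\omega|_\Sigma=0$.

*Remark.* Over $Z_\lambda$ with $\lambda=e^{2\pi iu/N}$, the quadric becomes $\sum z_i^2=1+u$, which has a node at $u=-1$. So $\Sigma$ comes from a vanishing cycle of the $\mathbb Q$-Gorenstein smoothing. Undoing the rational blow-down keeps this sphere and removes all the moduli.

### 3.7 No nodal degenerations

Suppose a degeneration as in part 4 exists. By simultaneous resolution, $X$ is deformation equivalent to a surface containing a $(-2)$-curve. A rigid minimal surface of general type is isomorphic to every surface deformation equivalent to it [BC, Theorem 1.3]. So $X$ contains a $(-2)$-curve, contradicting the ampleness of $K_X$. This proves Theorem A. ∎

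## 4. Proof of Theorem B

Fix $d\ge3$. We construct $\lfloor d/2\rfloor+1$ smoothings of one surface and separate them by a discrete invariant. Adding very ample branch curves to control deformations is an idea from [FP], [Ma] and [Va]. Here we choose them so that the cover is also simply connected and all its limits can be identified.

### 4.1 The configurations

Let $Q=\mathbb P^1\times\mathbb P^1$ have coordinates $(x,y)$, vertical class $F_1$ and horizontal class $F_2$. Choose a rational function $w(x)$ of degree $d$ for which $0,\frac14,\frac12,1,\infty$ are regular values. Let $a_1,\dots,a_d$ be its zeros and $b_1,\dots,b_d$ its poles.

For small $t$ consider the following $2d+5$ curves: the verticals $x=a_i$ and $x=b_i$, the horizontals $y=0,1,\infty$, and
$$\Gamma:\ y=1+\frac{t^2-1/4}{w(x)},\qquad\qquad\Gamma':\ y=w(x).$$
The last two meet where $y=w(x)=\frac12\pm t$. They are transversal for $t\ne0$, and simply tangent at $d$ points for $t=0$.

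Let $\xi_1,\dots,\xi_d$ be the local inverses of $w$ near $\frac12$. For an integer $0\le j\le d/2$, mark these points:

- $(a_i,\infty),(b_i,1)\in\Gamma$ and $(a_i,0),(b_i,\infty)\in\Gamma'$, for $1\le i\le d$;
- one *private* point on each of the $2d+5$ curves, lying on no other (the one on $\Gamma$ has constant $x$-coordinate);
- points $f_1,\dots,f_r$ on none of the curves, where $r$ is chosen below;
- $q_k=(\xi_k(\frac12\pm t),\frac12\pm t)$ for $1\le k\le d$, with sign $+$ exactly when $k\le j$.

Let $Y^j_t$ be the blow-up of $Q$ at the marked points. The surface $Y^j_0$ does not depend on $j$.

The *special curves* are the strict transforms of the $2d+5$ curves together with the exceptional curves $E_{q_k}$. Let $S$ be their sum. For small $t\ne0$ it has normal crossings. For $t=0$ it has, besides nodes, $d$ ordinary triple points $\tilde\Gamma\cap\tilde\Gamma'\cap E_{q_k}$.

Let $m$ be the number of marked points. The blow-up of $Q$ at *any* $m$ distinct ordered points has the same unimodular Picard lattice $\Lambda$, of rank $\rho=m+2$, with canonical class $K$. Put
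$$A=(m+2)(F_1+F_2)-\sum_pE_p.$$
Each $F_1+F_2-E_p$ is nef. So on every such blow-up, $A$ is ample and the $E_p$ are the only curves of $A$-degree 1.

### 4.2 The auxiliary curves and the group

Let
$$\Lambda_0=\{\beta\in\Lambda:\ \beta\cdot E_{q_k}\text{ is even for all }k\}.$$
For $\beta\in\Lambda$ put $\bar\beta=(\beta\cdot E_{f_i}\bmod 2)_i\in\mathbb F_2^r$. Let $\mathbf 1=(1,\dots,1)$ and $\Omega=\mathbb F_2^r\setminus\{0,\mathbf 1\}$.

**Lemma 3.** For large $r$ there are a basis of $\Lambda_0$ and classes $h_u\in\Lambda_0$, indexed by $u\in\Omega$, such that:

- $\bar h_u=u$;
- $\sum h_u=A-2K-S$;
- each basis vector equals $h_u-h_{u'}$ for eight pairwise disjoint pairs $\{u,u'\}$.

*Proof.* Start from the basis consisting of $F_1$, $F_2$, the $2E_{q_k}$ and the remaining $E_p$. Add $E_{f_1}$ where necessary, so that every basis vector $\beta$ has $\bar\beta\ne0$.

Since $\rho-r$ is fixed, we may assume $2^r>32\rho+4$. We can then greedily choose $8\rho$ disjoint pairs $\{u,u+\bar\beta\}\subset\Omega$, eight for each $\beta$. On each pair choose lifts to $\Lambda_0$ that differ by $\beta$.

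Some indices remain. Choose arbitrary lifts for all but one of them, and define the last class by the required sum. The class $A-2K-S$ lies in $\Lambda_0$ and has residue $\mathbf 1=\sum_{u\in\Omega}u$. So the last class lies in $\Lambda_0$ and has the correct residue. ∎

Put $H_u=2\ell A+h_u$, with $\ell$ large. Let $\{D_i\}$ be the list of all special classes and all $H_u$. Then
$$2K+\sum D_i=cA,\qquad c=1+2\ell|\Omega|\ \text{ odd}.\tag{4}$$
Lemma 3 also gives:

> $(**)$ After deleting any seven of the $H_u$, the rest generate $\Lambda_0$.

Let $G$ be the $\mathbb F_2$-vector space with generators $g_i$ and relations $\sum_i(\beta\cdot D_i)g_i=0$ for $\beta\in\Lambda$. It does not depend on $\ell$. Give $D_i$ the label $g_i$. By unimodularity, the characters of $G$ correspond to the subsets of the list whose sum lies in $2\Lambda$. So the classes $L_\chi$ exist.

**Lemma 4.**

(a) Every $E_{q_k}$ has label $g_\Gamma+g_{\Gamma'}$. All labels are nonzero, and they are distinct except that the $E_{q_k}$ share one.

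(b) For $\chi\ne0$, the sum $B_\chi$ includes at least three of the $H_u$.

*Proof.* (a) The first claim is the relation for $\beta=E_{q_k}$. Suppose $\beta$ is odd on at most two of the $D_i$. By $(**)$ it is even on $\Lambda_0$, so modulo 2 it is a sum of some of the $E_{q_k}$. It is then odd exactly on those $E_{q_k}$ and, if their number is odd, on $\tilde\Gamma$ and $\tilde\Gamma'$. So the only nontrivial relations with at most two terms equate the labels of two $E_{q_k}$.

(b) Intersecting $B_\chi$ with the $E_{f_i}$ shows that the indices $u$ that occur sum to zero. They are distinct and nonzero, so there are none or at least three. Suppose there are none. Intersecting with the exceptional curves of the private points, and then with the $E_{q_k}$, shows that $B_\chi$ is empty. ∎

Let $\delta_g\in\Lambda$ be the sum of the $D_i$ with label $g$. By (b), $L_\chi$ equals $\nu\ell A$ plus a class independent of $\ell$, with $\nu\ge3$.

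The class $A$ is relatively ample over the variety of $m$-tuples of distinct points of $Q$. By relative Serre vanishing and duality we can fix $\ell$ so that the following holds on *every* such blow-up $Y$. Each $H_u$ is very ample with $H^1(H_u)=0$, and
$$H^0(\delta_g-L_\chi)=H^1(-L_\chi)=H^1(T_Y(-L_\chi))=0\quad\text{for all }g\text{ and all }\chi\ne0.\tag{5}$$

### 4.3 The smoothings

On the common surface $Y^j_0$ choose general curves in the classes $H_u$, independently of $j$. They extend to each family $Y^j_t$ because $H^1(H_u)=0$. Let $X^j_t$ be the $G$-cover branched over $D=S+\sum H_u$.

By Lemma 4(a), (F3) and (F4), the surface $X^j_t$ is smooth for small $t\ne0$. The central fibre is independent of $j$ and has only singularities $\frac14(1,1)$. By (4), twice the canonical class of each family is Cartier and relatively ample.

Embed the families by a large multiple of this class, with the same embedding of the central fibre. Catanese's theorem shows that **the surfaces $X^j_t$, $t\neq0$, are canonically symplectomorphic.**

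**They are simply connected.** Write $Y=Y^j_t$. The exceptional curve of a private point meets $S$ once, transversally. So the meridians of the $2d+5$ curves are trivial in $\pi_1(Y\setminus S)$. A meridian of $E_{q_k}$ is a product of meridians of $\tilde\Gamma$ and $\tilde\Gamma'$. Hence $\pi_1(Y\setminus S)=1$.

By Nori's theorem $\pi_1(Y\setminus D)$ is abelian. So $\Pi=H_1(Y\setminus D;\mathbb F_2)$. The standard presentation of this group by meridians is the presentation defining $G$. By (F3), $\pi_1(X^j_t)=1$.

### 4.4 A discrete invariant

A *marked cover* is a surface $X$ with at most rational double points, together with a faithful $G$-action and an identification of $Y=X/G$ with a blow-up of $Q$ at $m$ distinct ordered points, such that each branch divisor $D_g$ has class $\delta_g$. By (4), $K_X$ is ample. The $D_g$ are reduced and have no common components, but they may be singular.

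**Lemma 5.** On a marked cover, the labels of the divisors $D_g$ through any point are linearly independent.

*Proof.* The pair $(Y,\frac12D)$ is klt [KM, 5.20], so $D$ has multiplicity at most 3 everywhere. The only possible dependence is therefore $g_1+g_2+g_3=0$.

At a point of $X$ over such a point, choose a local generator of $\omega_X$ that is an eigenvector of the stabilizer. Each $g_i$ fixes a curve through the point, so it multiplies the generator by $-1$. This contradicts $g_1+g_2+g_3=0$. ∎

Consider the images in $Q$ of the special branch divisors of a marked cover. Their classes force them to pass through the prescribed marked points. We get $2d$ distinct verticals $x=a_i$, $x=b_i$, and three distinct horizontals, which we normalize to $y=0,1,\infty$.

The image $\Gamma$ has an equation $\alpha(x)(y-1)=\beta(x)$, where $\alpha,\beta$ are forms of degree $d$ with $\alpha(a_i)=\beta(b_i)=0$. Neither form is zero, since $\Gamma$ contains none of the three horizontals. The same reasoning applies to $\Gamma'$. Hence
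$$\Gamma:\ y=1+\lambda/w,\qquad\Gamma':\ y=w,$$
where $\lambda\ne0$ and $w$ has zeros $a_i$ and poles $b_i$.

So the $y$-coordinate of each $q_k$ is a root of $y(y-1)=\lambda$. If this root were double, $\Gamma$ and $\Gamma'$ would be tangent at $q_k$. Their strict transforms would then meet on $E_{q_k}$, contradicting Lemmas 4(a) and 5.

The two roots are therefore distinct, and they divide $q_1,\dots,q_d$ into two sets, one possibly empty. Call the size of the smaller set the *type* of the marked cover. Since the roots never coincide, the type is locally constant in families of marked covers. The cover $X^j_t$, $t\ne0$, has type $j$.

Let $\mathfrak M$ be Gieseker's moduli space [Gi] of canonical models with the given invariants. Let $\mathfrak M_j\subset\mathfrak M$ be the set of surfaces admitting a structure of marked cover of type $j$.

### 4.5 The set $\mathfrak M_j$ is open

Let $X$ be a marked cover. By Lemma 5 and (F2), it is locally $\{z_i^2=f_i\}$. So the ramification divisors $R_g$ are Cartier, $2R_g=\pi^*D_g$, and there is an exact sequence
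$$0\to\pi^*\Omega_Y\to\Omega_X\to\bigoplus_g\mathcal O_{R_g}(-R_g)\to0.$$
It gives a $G$-equivariant exact sequence
$$\bigoplus_gH^0(R_g,\pi^*\mathcal O(D_g))\to\operatorname{Ext}^1(\Omega_X,\mathcal O_X)\to H^1(X,\pi^*T_Y).$$
The $\chi$-parts of the outer terms are
$$\bigoplus_{\chi(g)=0}H^0(D_g,\mathcal O(D_g-L_\chi))\qquad\text{and}\qquad H^1(T_Y(-L_\chi)).$$
For $\chi\ne0$ both vanish by (5). So $G$ acts trivially on the tangent space of the universal deformation space of $X$, and hence on that space. It therefore acts on every nearby fibre.

The quotients of these fibres are small deformations of $Y$. Since $(-1)$-curves are stable and $Q$ is rigid, they are again blow-ups of $Q$ at $m$ distinct points. The classes $L_\chi$ stay constant, and they determine the classes of the $D_g$. So all nearby fibres are marked covers, of the same type.

### 4.6 The set $\mathfrak M_j$ is closed

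Marked covers are parametrized by a scheme of finite type, namely by the points and the equations of the $D_g$. So $\mathfrak M_j$ is constructible. It suffices to consider a family $\mathcal X\to(B,0)$ of canonical models over a smooth pointed curve, which is a family of marked covers of type $j$ over $B\setminus0$. We must show that $X_0\in\mathfrak M_j$. We shrink $B$ freely.

The $G$-action extends to $\mathcal X$ by uniqueness of relative canonical models. It is faithful on $X_0$, as one sees by linearizing at a smooth point. Put $\mathcal Y=\mathcal X/G$. Its central fibre $Y_0=X_0/G$ is irreducible and normal, with quotient singularities. By taking closures, each class in $\Lambda$ defines a Weil divisor class on $\mathcal Y$.

*Step 1: the classes in $\Lambda_0$, and $K_{\mathcal Y}$, are Cartier.* The stabilizer of a point of $X_0$ acts faithfully on the Zariski tangent space, which has dimension at most 3. So it has at most seven nonzero elements. The $H_u$ have distinct labels, so each point of $Y_0$ lies on the closures of at most seven of them. By $(**)$, every class in $\Lambda_0$ is represented by a divisor missing that point. So it is Cartier.

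Stabilizers act trivially on the fibres of $\omega_{\mathcal X}^{\otimes2}$, so this bundle descends to $\mathcal Y$. By (4), $cA$ is Cartier and relatively ample. Since $c$ is odd and $2A\in\Lambda_0$, the class $A$ is Cartier. Since $K-A\in\Lambda_0$, so is $K_{\mathcal Y}$.

*Step 2: $Y_0$ is smooth.* By Step 1 its quotient singularities are Gorenstein, hence rational double points. By simultaneous resolution, its minimal resolution $Y'$ has $b_2(Y')=\rho$. Restricting $\Lambda_0$ to $Y_0$ preserves intersection numbers, so its pullback spans $H^2(Y',\mathbb Q)$. An exceptional curve of $Y'\to Y_0$ would be orthogonal to all of $H^2(Y',\mathbb Q)$. So there is none.

*Step 3: $X_0$ is a marked cover.* Now $\mathcal Y\to B$ is smooth and $\operatorname{Pic}Y_0=\Lambda$. At a general point of any curve of $X_0$, the map $\mathcal X\to B$ is smooth and the stabilizer's action can be linearized over $B$. So the branch divisors of $X_0\to Y_0$ are the flat limits of the $D_g$. They have classes $\delta_g$ and no common components.

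By semicontinuity each class $E_p$ is effective on $Y_0$. It has $A$-degree 1, so it is an irreducible $(-1)$-curve. These curves are pairwise disjoint. Contracting them gives a smooth surface $Q_0$ with Picard group $\mathbb ZF_1\oplus\mathbb ZF_2$.

Two of the vertical branch divisors give members of $|F_1|$ on $Q_0$ with no common component. Since $F_1^2=0$, they span a base-point-free pencil. The horizontal ones do the same for $F_2$. The resulting morphism $Q_0\to Q$ has degree $F_1\cdot F_2=1$. It is an isomorphism because $b_2(Q_0)=2$.

So $\mathcal X$ is a family of marked covers also at $0$. By local constancy, $X_0$ has type $j$.

### 4.7 The deformation types are distinct

By §§4.5–4.6, each $\mathfrak M_j$ is a union of connected components of $\mathfrak M$. It is also stable under complex conjugation. It remains to rule out a second structure of marked cover of a different type.

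Fix $Y=Y^j_t$ with $t\ne0$. An automorphism of $Y$ preserving $A$ permutes the $E_p$. So it comes from an automorphism of $Q$ preserving the marked set. This set has at least three $x$-coordinates and three $y$-coordinates, so there are finitely many such automorphisms.

By (4), every automorphism of $(Y,D)$ preserves $A$. After replacing one very ample curve $H_u$ by a general member of its linear system, the pair $(Y,D)$ therefore has no nontrivial automorphism. Let $X_j$ be the resulting cover. It is a smooth deformation of $X^j_t$ and lies in $\mathfrak M_j$.

Now $G$ is its own normalizer in the finite group $\operatorname{Aut}(X_j)$. A proper subgroup of a finite 2-group is never its own normalizer, so $G$ is a Sylow 2-subgroup.

Suppose $X_j\in\mathfrak M_i$, through a second structure with quotient pair $(Y',D')$. The two copies of $G$ are conjugate by Sylow's theorem, so $(Y,D)\cong(Y',D')$. This isomorphism preserves $A$, so it descends to an automorphism $\psi$ of $Q$.

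The components of $D$ of $A$-degree 1 are exactly the $d$ curves $E_{q_k}$, and $D'$ contains the $d$ curves $E_{q'_k}$. Hence $\psi$ maps $\{q_k\}$ onto $\{q'_k\}$. The $q_k$ have $d\ge3$ distinct $x$-coordinates, while the $q'_k$ have at most two $y$-coordinates. So $\psi$ does not exchange the factors of $Q$. It therefore preserves the partition by $y$-coordinate, and $i=j$.

Thus for $i\ne j$, the surface $X_j$ is deformation equivalent neither to $X_i$ nor to its conjugate. By §4.3, the surfaces $X_0,\dots,X_{\lfloor d/2\rfloor}$ just defined are simply connected and canonically symplectomorphic. Taking $d\ge\max(3,2k)$ proves Theorem B. ∎
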